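\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\IA{{\rm IA}}\def\IO{{\rm IO}}\def\FP{{\rm FP}}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}\def\St{{\rm St}}
\def\Aut{{\rm Aut}}\def\Out{{\rm Out}}\def\Hom{{\rm Hom}}
\def\Cut{{\rm Cut}}\def\Nov{{\rm Nov}}
\DeclareMathOperator{\dep}{dep}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}
\def\calD{{\mathcal D}}\def\calF{{\mathcal F}}\def\calL{{\mathcal L}}
\def\calO{{\mathcal O}}\def\calS{{\mathcal S}}
\def\phi{\varphi}

\begin{document}

\title[The Johnson filtration of $\Aut(F_n)$]{All terms of the Johnson filtration of $\Aut(F_n)$ are of type $\FP_{n-2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 3$ and let $\IA_n$ be the kernel of $\Aut(F_n)\to\GL_n(\Z)$. We prove that $\IA_n$ is of type $\FP_{n-2}$, and that so is every subgroup of $\IA_n$ containing a term of its lower central series. In particular, every term of the Johnson filtration, however deep, has finitely generated homology in all degrees up to $n-2$. The main topological ingredient is that the complex of homologous spheres in $\#_n S^1\times S^2$ is $(n-3)$-acyclic.
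\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Johnson filtration}
Let $F_n$ be a free group of rank $n$. Write $\gamma_kG$ for the lower central series of a group $G$. The automorphisms of $F_n$ acting trivially on $F_n/\gamma_{k+1}F_n$ form a group $\IA_n(k)$, and these groups make up the \emph{Johnson filtration}, introduced by Andreadakis \cite{An}. Its first term is denoted by $\IA_n$, and the image of $\IA_n$ in $\Out(F_n)$ by $\IO_n$. One has $\gamma_k\IA_n\subseteq\IA_n(k)$.

Magnus \cite{Ma} proved that $\IA_n$ is finitely generated. Ershov and He \cite{EH} proved the same for $[\IA_n,\IA_n]$ when $n\geq4$. Church, Ershov and Putman \cite{CEP} extended this to $\gamma_k\IA_n$ when $n$ exceeds a linear function of $k$.

Beyond finite generation, Krsti\'c and McCool \cite{KM} showed that $\IA_3$ is not finitely presented. Bestvina, Bux and Margalit \cite{BBM1} showed that $H_{2n-4}(\IO_n)$ is not finitely generated. On the positive side, Day and Putman \cite{DP} proved that $H_2(\IA_n)$ is a finitely generated $\GL_n(\Z)$-module for $n\geq 6$, and Ershov \cite{Er} proved finite presentability for certain groups between $\IA_n$ and $\Aut(F_n)$. For the Torelli group of a surface of genus $g$, Gaifullin \cite{Ga} recently proved that the homology is finitely generated up to degree $g-2$.

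\subsection{Higher finiteness properties}
A group $K$ is of type $\FP_d$ if $\Z$ has a free $\Z K$-resolution which is finitely generated in degrees at most $d$. Here is our main result.

\begin{Theorem}\label{main}
Let $n\geq3$, and let $G$ be $\IA_n$ or $\IO_n$. Every subgroup $K$ of $G$ containing $\gamma_NG$ for some $N$ is of type $\FP_{n-2}$.
\end{Theorem}

There is no condition relating $N$ to $n$. For $n=3$ the theorem says that $K$ is finitely generated. This includes $[\IA_3,\IA_3]$, which was expected in \cite{EH} not to be finitely generated.

\begin{Corollary}
Let $n\geq 3$, $k\geq1$ and $i\leq n-2$. Then $H_i(\IA_n(k);A)$ is finitely generated for every module $A$ which is finitely generated over $\Z$. The same holds for finite index subgroups of $\IA_n(k)$.
\end{Corollary}

\subsection{The complex of homologous spheres}
Let $M_n=\#_nS^1\times S^2$, and let $\phi\in H_2(M_n)=H^1(F_n)$ be primitive. Let $\calS_\phi$ be the simplicial complex whose simplices are systems of disjoint spheres, each representing $\phi$. Its dimension is $n-2$.

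\begin{Theorem}\label{spheres}
$\widetilde H_i(\calS_\phi)=0$ for all $i<n-2$.
\end{Theorem}

This is a counterpart of Minahan's theorem on homologous curves \cite{Mi}. As in that paper, we use the complex of cycles of \cite{BBM2} and the weight function of Hatcher and Margalit \cite{HM}. We analyze the descending links by a different method, using posets of free factors of groupoids.

\subsection{On the proof of Theorem \ref{main}}
The idea of combining a complex of homologous curves with bounded generation of the arithmetic quotient is due to Gaifullin \cite{Ga}. Two obstacles arise in our setting.

First, a Dehn twist is a lift of a transvection which centralizes the stabilizer of its curve, whereas the stabilizer of a sphere has no such central element. We replace it with a vanishing theorem for Novikov homology.

Second, $\FP_d$ concerns a syzygy module, on which $\SL_n(\Z)$ acts only up to finitely generated errors. We control the accumulation of these errors using the centrality of $K_2$ for an infinite power of $\Z$.

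Finally, to pass from $G$ to $K$ we show that the Bieri--Renz invariant $\Sigma^{n-2}(G;\Z)$ is the whole character sphere. As in \cite{EH,CEP}, the action of $\GL_n(\Z)$ reduces this to suitably generic characters. A distortion argument then handles all deeper terms.

\subsection{Some closing comments}
For $n=3$ the exponent $n-2$ is optimal by \cite{BBM1}. We do not prove optimality for $n\geq4$. Our arguments are homological, and we do not address finite presentability.

\medskip\noindent
{\bf Organization.} Theorem \ref{spheres} is proved in \S\ref{sec:cycles}, after preparation in \S\ref{sec:factors}. In \S\ref{sec:nov} we study stabilizers of spheres, and in \S\ref{sec:column} the action on $\calS_\phi$. Theorem \ref{main} is proved for $K=G$ in \S\ref{sec:tame}, and in general in \S\ref{sec:johnson}.

\medskip\noindent
{\bf Notation.} A chain complex \emph{starts in degree $d$} if its homology vanishes in degrees less than $d$. We use the same words for a pair of spaces and for a graded homology group. For a space or poset $X$, we write $\dep X\geq d$ if $\widetilde H_i(X)=0$ for $i<d-1$. Equivalently, the augmented chain complex $\widetilde C(X)$, regraded by the number of vertices, starts in degree $d$. Thus $\dep\emptyset\geq0$, and lower bounds on $\dep$ add under joins.

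\section{Sphere systems and free factors}\label{sec:factors}

\subsection{Sphere systems}
In this section and the next, $M$ is a compact oriented $3$-manifold, each of whose components is a connected sum of copies of $S^1\times S^2$ and of handlebodies, possibly balls. Let $h(M)$ be the number of summands $S^1\times S^2$.

A \emph{sphere system} is an isotopy class of finite sets of disjoint, pairwise non-isotopic spheres, none bounding a ball. Boundary-parallel spheres are allowed. The components of the manifold $M|\sigma$ obtained by cutting along a system $\sigma$ are its \emph{pieces}. Call $\sigma$ \emph{simple} if every piece has $h=0$ and contains at most one component of $\partial M$.

We use the standard dictionary between sphere systems and free splittings, and the following facts for connected $M$.
\begin{itemize}
\item[(S1)] If $h(M)\geq1$, or if $\partial M$ has two components of positive genus, the complex of systems without boundary-parallel spheres is contractible (\cite[\S2]{Ha}, \cite[\S3]{HW}).
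\item[(S2)] The poset of simple systems containing a given system is contractible. This is the contractibility of Outer space, with marked points and relative to free factors, applied to each piece \cite{CV,Ha,GL}.
\end{itemize}

Let $Q$ be a set of boundary components meeting every component of $M$. Put
$$e(M,Q)=h(M)+|Q|-|\pi_0M|.$$
Let $Y(M,Q)$ be the complex of systems all of whose pieces contain a member of $Q$. When $|Q|=1$ these are the systems with connected complement. Cutting along $\sigma\in Y(M,Q)$ lowers $e$ by $|\sigma|$. The next lemma refines an argument of Hatcher \cite{Ha}.

\begin{Lemma}\label{Y}
Let $e=e(M,Q)$. Then $\dep Y(M,Q)\geq e$. Moreover, $\widetilde H_{e-1}(Y(M,Q))$ is generated by cycles each of which involves only the spheres of a single sphere system.
\end{Lemma}

\begin{proof}
Taking joins, we may assume that $M$ is connected and $e\geq1$. We induct on the maximal size of a system without boundary-parallel spheres, and then on $|Q|$.

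Let $S$ be the complex of systems without boundary-parallel spheres, except that spheres parallel to members of $Q$ are allowed when $|Q|\geq2$. Then $S$ contains $Y=Y(M,Q)$, and $S$ is either a cone or contractible by (S1).

In the dual graph of $\sigma\in S$, identify all vertices containing members of $Q$. Let $\tau\subseteq\sigma$ consist of the edges which are not then loops. Thus $\sigma\in Y$ exactly when $\tau=\emptyset$.

Filter $\widetilde C(S)/\widetilde C(Y)$ by $|\tau|$. The graded piece of $\tau$ is $\tau*\widetilde C(Y(M|\tau,Q'))$, where $Q'$ consists of $Q$ and one boundary sphere from each of the $c\geq1$ pieces missing $Q$. We have $e(M|\tau,Q')=e-|\tau|+c$. So this piece, graded by the number of vertices, starts in degree $e+c$. This proves the first assertion.

When $c=1$, a cycle $z$ of $Y(M|\tau,Q')$ gives a relative cycle $\tau*z$. Hence $\widetilde H_{e-1}(Y)$ is generated by the cycles $\partial\tau*z$. The second assertion follows by induction.
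\end{proof}

\subsection{Factors}
Suppose now that $Q$ consists of spheres. Regard them as points, and let $\pi$ be the fundamental groupoid of $M$ with object set $Q$.

A \emph{factor} is a subgroupoid $B\leq\pi$, with all objects, generated by arcs $\rho_1,\dots,\rho_k$ which have a dual sphere system: $\rho_i$ crosses the $i$th sphere once and misses the others. Write $e(B)=k$. Let $M_B$ be the complement of a regular neighborhood of the arcs, and let $Q_B$ be the set of its boundary components arising from $Q$.

The dictionary with free splittings and the Kurosh theorem give the following.
\begin{itemize}
\item $M_B$ is again a manifold of our class, and $e(M_B,Q_B)=e(M,Q)-e(B)$. Its sphere systems are the systems in $M$ whose complement carries $B$.
\item For $\sigma\in Y(M,Q)$, the factors carried by the complement of $\sigma$ are the factors of $M|\sigma$.
\item The factors contained in $B$ are the factors of the manifold with boundary $Q$ and fundamental groupoid $B$.
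\end{itemize}

Let $\calF_1(M)$ be the poset of nontrivial factors. Let $\calF_2(M)$ be the poset of factors connecting some two distinct members of $Q$. For $r\in\{1,2\}$, let $\calF'_r(M)\subseteq\calF_r(M)$ be defined by $e(B)<e(M,Q)$.

We recall the homological form of Quillen's fiber theorem \cite{Qu}.

\begin{Lemma}\label{quillen}
Let $f\colon X\to X'$ be a map of finite-dimensional posets. If $\dep f^{-1}(X'_{\geq x})+\dep X'_{<x}\geq d$ for all $x\in X'$, then the mapping cone of $f$ starts in degree $d$.
\end{Lemma}

The next result is related to those on free factors and partial bases in \cite{HV,SC}. As in \cite{SC}, the last degree is obtained by filling explicit cycles.

\begin{Proposition}\label{factors}
Let $r\in\{1,2\}$. Suppose that each component of $M$ contains at least $r$ members of $Q$, and put $e=e(M,Q)$. Then
\begin{itemize}
\item[(a)] $\dep\calF'_r(M)\geq e-1$;
\item[(b)] $\dep\calF_r(M)_{<B}\geq e(B)-1$ for all $B\in\calF_r(M)$;
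\item[(c)] $\dep\calF_r(M)\geq e$.
\end{itemize}
\end{Proposition}

\begin{proof}
We drop the index $r$ and induct on $e$. We may assume $e\geq1$.

Given $B$, let $B_0$ be the factor obtained by making trivial its components with fewer than $r$ objects. If $B_0\neq B$, the inequalities $B'\geq B'\cap B_0\leq B_0$ contract $\calF_{<B}$. Otherwise $\calF_{<B}$ is a poset of the form $\calF'$, with parameter $e(B)$. So (b) follows from (a) for parameters at most $e(B)$.

\smallskip
\underline{Step 1}: a complex surjecting onto the homology of $\calF'$.
For a simplex $\sigma$ of $Y=Y(M,Q)$, let $\calF_\sigma\subseteq\calF'$ consist of the factors carried by its complement. Let $Z$ be the poset of pairs $(\sigma,B)$ with $B\in\calF_\sigma$.

The preimage of $\calF'_{\geq B}$ in $Z$ is homotopy equivalent to $Y(M_B,Q_B)$. By Lemmas \ref{Y} and \ref{quillen}, the map $Z\to\calF'$ is onto on reduced homology in degrees at most $e-2$. Let $T$ be the total complex of
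$$\bigoplus_{\sigma\in Y}\widetilde C(\calF_\sigma),$$
where the summand of $\sigma$ is shifted by $\dim\sigma$. Up to a shift, $T$ is the mapping cone of $Z\to Y$. Since $\dep Y\geq e$, the natural map
\begin{equation}\label{onto}
H_i(T)\to\widetilde H_i(\calF')
\end{equation}
is onto for $i\leq e-2$.

\smallskip
\underline{Step 2}: filtering $T$.
Call a piece \emph{active} if it contains at least $r$ members of $Q$. Obtain $\sigma_0$ from $\sigma$ by deleting the spheres having the same inactive piece on both sides. The system $\sigma_0$ is nonempty. Let $M^0$ and $M^1$ be the unions of its active and inactive pieces. Then $\sigma\setminus\sigma_0$ is an arbitrary, possibly empty, simplex of $Y(M^1)$, and $\calF_\sigma$ deformation retracts onto $\calF(M^0)$.

Filter $T$ by the number of pieces and then by $|\sigma_0|$. The graded piece of $\sigma_0$ is equivalent to
$$\bigl(\sigma_0*\widetilde C(Y(M^1))\bigr)\otimes\widetilde C(\calF(M^0)).$$
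It starts in degree $|\sigma_0|+e(M^1)+e(M^0)-2=e-2$. With \eqref{onto}, this proves (a), and hence (b).

\smallskip
\underline{Step 3}: the last degree.
By (b), the map $\widetilde H_i(\calF')\to\widetilde H_i(\calF)$ is onto for $i\leq e-2$. It remains to see that $H_{e-2}(T)$ dies in $\calF$.

The lowest homology of a graded piece is generated by classes $(\sigma_0*y)\otimes z$. By Lemma \ref{Y} we may take $y$ to be supported in the complex $L\subseteq Y(M^1)$ of those simplices contained in one sphere system $\sigma_1$ of $M^1$. It suffices to find a cycle of $T$ which has this leading term and dies in $\calF$.

Embed in $M$ a graph with one edge crossing each sphere of $\sigma_0\cup\sigma_1$. Its vertices are the members of $Q$ and one point in each piece missing $Q$. If $r=2$ and a sphere has the same active piece on both sides, attach its edge to two distinct members of $Q$.

Put $K=\partial\sigma_0*L$ and $\widehat K=\sigma_0*L$. For a possibly empty simplex $\tau$ of $K$, let $B_\tau$ be the factor carried by the edges not dual to $\tau$. These edges include one dual to a sphere of $\sigma_0$. Its two ends are joined to $Q$ in the complement of $\tau\cup\sigma_0$, and to distinct members of $Q$ if $r=2$. Thus $B_\tau\in\calF$.

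For $\sigma\in\widehat K$ put $J_\sigma=\{\tau\in K:\tau\supseteq\sigma\}$. If $B\in\calF(M^0)$, then $B$ and $B_\tau$ generate a factor, since $B$ misses the spheres dual to the graph. This gives compatible maps $\calF(M^0)*J_\sigma\to\calF_\sigma$, and so a chain map
$$T'=\bigoplus_{\sigma\in\widehat K}\widetilde C(\calF(M^0)*J_\sigma)\longrightarrow T.$$
The poset $J_\sigma$ is contractible for $\sigma\in K$ and empty otherwise. Hence $T'$ is equivalent to $C(\widehat K,K)\otimes\widetilde C(\calF(M^0))$, and it supplies a cycle with the required leading term. Finally, $T'\to\widetilde C(\calF)$ factors through the augmented chains of $\calF(M^0)*J_\emptyset$. This space is contractible, since the empty simplex is the least element of $J_\emptyset$.
\end{proof}

\section{Proof of Theorem \ref{spheres}}\label{sec:cycles}

\subsection{Cycles and cuts}
Let $M$ be connected and $\phi\in H_2(M)$. Let $A=A(M,\phi)$ be the space of real linear combinations of disjoint oriented spheres representing $\phi$. Its open cells correspond to the oriented systems which carry $\phi$ with positive weights.

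The cycles supported on a simple system form a nonempty affine space. Together with (S2), this shows that $A$ is contractible. Let $W$ be the sum of the absolute values of the weights. It is linear on cells. It is integral at vertices, since incidence matrices of graphs are totally unimodular. Put $A_w=\{W\leq w\}$.

We need two cases. In the \emph{cyclic case}, $M=M_n$ and $\phi$ is primitive. Then $A_1=\calS_\phi$.

In the \emph{linear case}, the components of $\partial M$ are divided into nonempty sets $P$ and $Q$. A \emph{cut} is a sphere system which is the common frontier of a lower region containing $P$ and an upper region containing $Q$. We take $\phi$ to be the class of a cut. A point of $A$ is then the coboundary of a height function on pieces, equal to $0$ at $P$ and to $1$ at $Q$.

The functions with values in $[0,1]$ form a simplicial complex whose simplices are nested chains of cuts. Let $\Cut_w(M)$ be its full subcomplex on the cuts with at most $w$ spheres. Truncating heights does not increase $W$, so
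$$A_w\simeq\{W<w+1\}\simeq\Cut_w(M).$$

\begin{Proposition}\label{cuts}
In the linear case, put $h=h(M)$.
\begin{itemize}
\item[(a)] $\dep\Cut_w(M)\geq h+w$ for all $w\geq1$.
\item[(b)] If $Q$ is one sphere, deleting from $\Cut_1(M)$ the vertex parallel to $Q$ leaves a complex with $\dep\geq h$.
\item[(c)] If $P$ and $Q$ are both single spheres, deleting the vertices parallel to $P$ and to $Q$ leaves a complex $\calD_h$ with $\dep\calD_h\geq h-1$.
\end{itemize}
\end{Proposition}

Let (a$'$) be the special case of (a) in which $Q$ consists of $w+1$ spheres. Put $\kappa(M)=h(M)+|\pi_0\partial M|$. The following lemma is used both in the inductive proof of the proposition and in its application.

\begin{Lemma}\label{morse}
Let $w\geq2$.
\begin{itemize}
\item[(i)] In the linear case, assume {\rm(a$'$), (b), (c)} for manifolds with $\kappa\leq\kappa(M)$. Then $(A_w,A_{w-1})$ starts in degree $h(M)+w-1$.
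\item[(ii)] In the cyclic case, assume Proposition \ref{cuts}. Then $(A_w,A_{w-1})$ starts in degree $n-1$.
\end{itemize}
\end{Lemma}

\begin{proof}
By piecewise linear Morse theory, $A_w$ is obtained from $A_{w-1}$, up to homotopy, by attaching a product $\tau\times\operatorname{Cone}(L_\tau)$ for each cell $\tau$ on which $W$ is identically $w$. Here $L_\tau$ is the space of normal directions in which $W$ decreases.

\smallskip
\underline{Step 1}: the spaces $L_\tau$.
Call a piece of $\tau$ \emph{pinned} if it meets $\partial M$, and \emph{free} otherwise. One moves in the cell by raising and lowering free pieces. So its dimension is the number of free pieces, less one in the cyclic case.

Since $W$ is constant, a free piece $R$ has equally many incoming and outgoing spheres, say $l(R)$. It follows that, in the linear case, all heights lie in $[0,1]$. A pinned piece therefore has only outgoing or only incoming spheres, and we let $l(R)$ be their number. Every piece is thus an instance of the linear case. We orient it so that its upper boundary consists of $l(R)$ spheres of $\tau$.

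In the linear case, each component of $M\setminus R$ meets $\partial M$, as one sees by following spheres upwards or downwards. This gives $\kappa(R)\leq\kappa(M)$.

A normal direction consists of a sphere system in each $R$, with a function on its pieces. The function is taken modulo constants if $R$ is free, and it vanishes at $\partial M$ if $R$ is pinned. The derivative of $W$ is a sum over the pieces $R$. For a function with values in $[0,1]$, the summand is its weight in the linear problem for $R$, minus $l(R)$. Truncating and rescaling, we find that $L_\tau$ is equivalent to the join of the complexes $\Cut_{l(R)-1}(R)$.

Call $R$ \emph{large} if $l(R)\geq2$, and \emph{small} otherwise. A large piece contributes a join factor with $\dep\geq h(R)+l(R)-1$, by (a$'$). A small piece contributes the empty set.

\smallskip
\underline{Step 2}: grouping the cells.
In a face of $\tau$, a piece containing a large piece is large. Indeed, the deleted spheres contain no oriented cycle of the dual graph. As free pieces are balanced, two spheres leaving the large piece extend to edge-disjoint oriented paths leaving the new piece. If the new piece meets $Q$, use entering spheres instead.

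Filter the cells by the sum of $h(R)$ over small pieces, and then by the number of spheres adjacent to large pieces. A free small piece has $h\geq1$. So the only faces which do not lower the filtration are those which merge small pieces.

A graded piece is therefore indexed by a cell $\tau$ without adjacent small pieces. It consists of all subdivisions of the small pieces of $\tau$ by one-sphere cuts. Here we use $w\geq2$, which ensures that there is a large piece.

\smallskip
\underline{Step 3}: counting.
Count one dimension for every free piece. A small piece together with its subdivisions contributes at least $h(R)=h(R)+l(R)-1$ to the starting degree, by (b) or (c). A large piece contributes at least $h(R)+l(R)-1$, and one more if it is free. If there are $c$ pieces, then
$$h(M)=\sum_R h(R)+|\tau|-c+1.$$
In the linear case $\sum l(R)=|\tau|+w$, so the total is at least $h(M)+w-1$. In the cyclic case $\sum l(R)=|\tau|$, and a large free piece makes up for the missing dimension. The total is then at least $n-1$.
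\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Proposition \ref{cuts}]
We induct on $\kappa$. Note that $\kappa(M_B)=\kappa(M)-e(B)$.

When $Q$ consists of spheres, send a chain of cuts to the factor carried by its smallest upper region. This is a map of posets, if chains are ordered by reverse inclusion. The chains whose factor contains $B$ are the chains of cuts of $M_B$, with upper boundary $Q_B$. We apply Lemma \ref{quillen} and Proposition \ref{factors} three times.

For (a$'$), a cut with fewer than $|Q|$ spheres has an upper component containing two members of $Q$. So the map takes values in $\calF_2(M)$, which has $\dep\geq h+w$. For $B\in\calF_2(M)$ we have $h(M_B)\geq h-e(B)+1$. By induction,
$$\dep\Cut_w(M_B)+\dep\calF_2(M)_{<B}\geq h+w.$$
This proves (a$'$).

For (b), the target is $\calF_1(M)$, with $\dep\geq h$. The corresponding sum is at least $(h-e(B)+1)+(e(B)-1)=h$.

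For (c), the target is $\calF_1'(M)$, with $\dep\geq h-1$. By (b) with $P$ and $Q$ interchanged, the sum is at least $(h-e(B))+(e(B)-1)=h-1$.

These three statements now hold for all manifolds with the given $\kappa$. By Lemma \ref{morse}(i), the pair $(A,A_w)$ starts in degree $h+w$. Since $A$ is contractible, (a) follows.
\end{proof}

By Lemma \ref{morse}(ii), the pair $(A,\calS_\phi)$ starts in degree $n-1$. This proves Theorem \ref{spheres}.

\section{Novikov homology and two marked points}\label{sec:nov}

\subsection{Preliminaries}
Let $\chi\colon H\to\R$ be a character. The Novikov ring $\Nov(H,\chi)$ consists of the formal integral combinations of elements of $H$ having finitely many terms below each level of $\chi$. Write $\nu(H,\chi)\geq d$ if $H_*(H;\Nov(H,\chi))$ starts in degree $d$. If $\chi\neq0$, then $\nu(H,\chi)\geq1$.

We use three standard facts. The first two are the tools behind Meinert's criteria; see \cite{MMV}.
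\begin{itemize}
\item[(N1)] Let $\Z H_i\to\Lambda_i$ be ring homomorphisms such that $H_*(H_i;\Lambda_i)$ starts in degree $d_i$. Then $H_*(\prod H_i;V)$ starts in degree $\sum d_i$ for every $\bigotimes\Lambda_i$-module $V$. Indeed, over $\Lambda_i$ a free resolution becomes equivalent to a projective complex concentrated in degrees at least $d_i$.
\item[(N2)] Let $H$ act on $X$ with $\dep X\geq d$. Suppose that a normal subgroup $N$ acts trivially, and that $H_*(N;V)$ starts in degree $j$. Then the map $H_i^H(X;V)\to H_i(H;V)$ from equivariant homology is onto for $i<d+j$.
\item[(N3)] Let $C$ be a finite complex of finitely generated free $\Z H$-modules, and let $\psi\colon H\to\Z^m$ be onto. The set of nonzero $\lambda\in\Hom(\Z^m,\R)$ for which $\Nov(H,\lambda\psi)\otimes_H C$ starts in degree $d$ is open. If it contains all nonzero $\lambda$, then over $\Z[\ker\psi]$ the complex $C$ is equivalent to a projective complex finitely generated in degrees less than $d$ \cite{BR,FGS}.
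\end{itemize}

Let $M_{m,s}$ be $M_m$ with $s$ balls removed. We also regard these as marked points. Let $\Gamma_{m,s}$ be its mapping class group modulo twists about spheres, so that $\Gamma_{m,0}=\Out(F_m)$ and $\Gamma_{m,1}=\Aut(F_m)$. Let $G_{m,s}$ be the kernel of the action on $H_1(M_m)$.

The stabilizer of a system of oriented spheres is the product of the groups of its pieces. Forgetting $j$ points gives a surjection $\Gamma_{m,s+j}\to\Gamma_{m,s}$. If $s\geq1$ or $m\geq2$, its kernel is $F_m^{\,j}$, whose factors push the individual points.

Let $\tau$ be a system in $M_{m,s}$, with dual tree $T_\tau$ in the universal cover. The preimage in $\Gamma_{m,s+j}$ of the stabilizer of $\tau$ acts on the contractible cube complex $T_\tau^{\,j}$. A cube places each of the $j$ points in a piece or on a sphere. Its dimension is the number of points on spheres. Its stabilizer is the product of the groups of the pieces, with the points inside them marked.

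\subsection{Two marked points}
Let $p,q$ be marked points. Define $\psi\colon G_{m,s}\to\Z^m$ by $\psi(g)=[g\rho-\rho]$, where $\rho$ is an arc from $p$ to $q$.

\begin{Proposition}\label{generic}
If $\lambda\colon\Z^m\to\R$ is injective, then $\nu(G_{m,2},\lambda\psi)\geq m$.
\end{Proposition}

\begin{proof}
Add a third point $o$. As $G_{m,2}$ is a retract of $H=G_{m,3}$, compatibly with $\psi$, it suffices to prove $\nu(H,\lambda\psi)\geq m$. We induct on $m$. Let $V=\Nov(H,\lambda\psi)$.

Forgetting $q$, the group $H$ acts on the complex $\calD_m$ of spheres separating $p$ from $o$. The subgroup pushing $q$ acts trivially and has $\nu\geq1$. By (N2), it suffices to show that $H_*^H(\calD_m;V)$ starts in degree $m$.

We compute this homology from the double complex $\bigoplus_\tau C(T_\tau)$. Number the pieces of $\tau$ from $p$ to $o$, and let $m_0,\dots,m_k$ be their ranks. A cell of $T_\tau$ places $q$ in some piece $i$ or on the upper sphere of that piece. Filter by the total rank $m'=m_{i+1}+\dots+m_k$, and then by $i$. In the associated graded complex, the differential only merges pieces above piece $i$, or moves $q$ from the upper sphere into piece $i$.

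Each piece $j<i$ has group $G_{m_j,2}$, with a character of the same kind. It contributes $m_j$ to the starting degree, and its upper sphere contributes one more. One must subtract $1$ from the total, to pass from the number of spheres to the dimension.

If $m'=0$, then $i=k\geq1$, and the last piece contributes $m_k$. The total is at least $m+k-1\geq m$.

Let $m'>0$. The upper sphere of piece $i$ and the subdivisions above it contribute at least $1+(m'-1)=m'$, by Proposition \ref{cuts}(c). The group of piece $i$ is $F\rtimes G_{m_i,2}$, where $F=F_{m_i}$ pushes the upper sphere and is killed by $\psi$.

The positions of $q$ give the complex $\Z F\to\Z$, which is the augmentation ideal $I$ placed in degree one. The module $I$ is free over $\Z F$. The action of $G_{m_i,2}$ on $V\otimes_FI\cong V^{m_i}$ is its action on $V$, twisted by matrices over $\Z F$. Since $\psi(F)=0$, this action extends to the Novikov ring. So piece $i$ contributes $m_i+1$. By (N1), the total is at least $m+i\geq m$.
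\end{proof}

We need a version which is uniform in $\lambda$. Let $H=G_{m,2}$ and $N=\ker\psi$. Take the ring of left $\Z N$-linear endomorphisms of $\Z H$, acting on the right. Divide it by the ideal of those whose image is supported over a finite subset of $H/N=\Z^m$. Call the quotient $\Lambda_m$. Right multiplication gives a homomorphism $\Z H\to\Lambda_m$.

\begin{Proposition}\label{uniform}
If $\IA_m$ is of type $\FP_{m-2}$, then $H_*(G_{m,2};\Lambda_m)$ starts in degree $m$. The hypothesis is vacuous for $m\leq2$.
\end{Proposition}

\begin{proof}
Write $H=F\rtimes\IA_m$, where $F=F_m$ pushes $q$. Let $E$ be a free resolution for $\IA_m$, finitely generated in degrees at most $m-2$. Then $C=E\otimes(I\to\Z F)$ is a free resolution for $H$.

Consider the finite subcomplexes $C'$ obtained from $E_{\leq m-2}$ and finitely many basis elements of $E_{m-1}$. If $H_0(F;V)=0$, then $V\otimes_H(C/C')$ starts in degree $m$. The same holds for the quotient of two such subcomplexes.

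It follows that $\nu(H,\lambda\psi)\geq m$ if and only if some $\Nov(H,\lambda\psi)\otimes_H C'$ starts in degree $m$. Here we use that the lowest homology of a finite complex of finitely generated free modules is finitely generated. Every larger $C'$ then has the same property.

By (N3), the set of such $\lambda$ is open. It is $\GL_m(\Z)$-invariant, and it is nonempty by Proposition \ref{generic}. Since $\GL_m(\Z)$ acts minimally on the sphere of rays, the set contains every nonzero $\lambda$. By compactness, one complex $C'$ works for all $\lambda$.

As a right $\Z H$-module, $\Lambda_m$ is the cokernel of the inclusion
$$\Bigl(\prod\Z N\Bigr)\otimes_{N}\Z H\longrightarrow\prod\Z H,$$
the products being indexed by $\Z^m$. Tensoring with $C'$ and taking homology gives the natural maps
$$H_i\Bigl(\Bigl(\prod\Z N\Bigr)\otimes_NC'\Bigr)\to\prod H_i(C').$$
By (N3) these are bijective for $i\leq m-2$ and onto for $i=m-1$. So $\Lambda_m\otimes_HC'$ starts in degree $m$. Finally, $H_0(F;\Lambda_m)=0$, since $F$ is finitely generated and maps onto $\Z^m$. Hence $\Lambda_m\otimes_H C$ starts in degree $m$ as well.
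\end{proof}

\section{The preimage of a column subgroup}\label{sec:column}

Let $G=\IO_n$, and let $\phi$ be primitive. Let $P\cong\ker\phi$ be the group of transvections $x\mapsto x+\phi(x)v$ with $v\in\ker\phi$. Let $\Gamma_P$ be its preimage in $\Out(F_n)$.

\begin{Theorem}\label{column}
Assume that $\IA_m$ is of type $\FP_{m-2}$ for all $m<n$. Then for every index set and every $k\leq n-3$, the map
$$H_k\Bigl(G;\prod\Z G\Bigr)\longrightarrow H_k\Bigl(\Gamma_P;\prod\Z\Gamma_P\Bigr)$$
is injective.
\end{Theorem}

\begin{proof}
For $P'\leq P$, let $V(P')\subseteq\prod\Z\Gamma_P$ consist of the families whose members are all supported over one finite union of cosets of $P'$. The module $V(0)$ is induced from $\prod\Z G$. So it suffices to show that $H_*(\Gamma_P;V(P)/V(0))$ starts in degree $n-1$. By Theorem \ref{spheres} and (N2), we may instead prove this for the equivariant homology of $\calS_\phi$.

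A simplex of $\calS_\phi$ cuts $M_n$ into a cycle of pieces $M_{m_i,2}$, with $m_i\geq1$ and $\sum m_i=n-1$. It gives a decomposition $P=\bigoplus P_i$. Its stabilizer is $\prod G_{m_i,2}$, which maps onto $P$ by the homomorphisms $\psi$. For a set $J$ of pieces, put
$$P_J=\bigoplus_{i\in J}P_i,\qquad V_J=V(P_J)\Big/\sum_{i\in J}V(P_{J\setminus\{i\}}).$$

Let $N_i$ be the kernel of $\psi$ in $G_{m_i,2}$. Then
$$\Z\Gamma_P=\Z G\otimes_{\prod N_i}\bigotimes_i\Z G_{m_i,2}.$$
So the $\Z N_i$-linear endomorphisms of $\Z G_{m_i,2}$ act on each $V(P_J)$, and these actions commute for distinct $i$. An endomorphism whose image is supported over a finite subset of $P_i$ carries $V(P_J)$ into $V(P_{J\setminus\{i\}})$. Hence $V_J$ is a module over $\bigotimes_{i\in J}\Lambda_{m_i}$.

Filter the coefficients over each simplex by the submodules $\sum_{|J|\leq j}V(P_J)$. Face maps merge pieces, so they preserve this filtration. Separating supports shows that the $j$th quotient is $\bigoplus_{|J|=j}V_J$. Thus, for $j\geq1$, we must consider simplices with $j$ distinguished pieces. A face which merges two distinguished pieces acts as zero.

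Filter further by the total rank of the undistinguished pieces. The only remaining face maps merge two undistinguished pieces. Count one dimension for each piece, and subtract one at the end.

A maximal block of consecutive undistinguished pieces, of total rank $m$, contributes at least $1+(m-1)=m$, by Proposition \ref{cuts}(c). A distinguished piece contributes at least $1+m_i$, by Proposition \ref{uniform} and (N1). The total is at least $(n-1)+j-1\geq n-1$.
\end{proof}

\section{Proof of Theorem \ref{main} for $\IA_n$ and $\IO_n$}\label{sec:tame}

Since $\IA_n$ is an extension of $G=\IO_n$ by $F_n$, it suffices to treat $G$. We induct on $n$. By Magnus' theorem, $G$ is of type $\FP_1$. Assume that $G$ is of type $\FP_k$, where $1\leq k\leq n-3$. In particular $n\geq4$.

Choose a partial resolution $E_k\to\dots\to E_0$ of $\Z$ by finitely generated free $\Z G$-modules. We must prove that
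$$R=\ker(E_k\to E_{k-1})$$
is finitely generated. Call a subset of $R$ \emph{bounded} if it lies in a finitely generated submodule.

\subsection{Lifts}
Let $\Gamma$ be the preimage of $\SL_n(\Z)$ in $\Out(F_n)$. Both $\Gamma$ and $\SL_n(\Z)$ are finitely presented and of type $\FP_\infty$.

For $\gamma\in\Gamma$, there are chain maps of $E$ over the identity of $\Z$ which are semilinear for conjugation by $\gamma$. We call their restrictions to $R$ \emph{lifts} of $\gamma$, or of its image in $\SL_n(\Z)$. Lifts carry submodules to submodules, and bounded sets to bounded sets.

For lifts $f,f'$ of the same matrix, write $f\equiv f'$ modulo a submodule $N$ if $(f-gf')(R)\subseteq N$, where $g\in G$ is such that $f$ and $gf'$ lift the same element of $\Gamma$. This implies $f(L)+N=f'(L)+N$ for every submodule $L$. Constructing a chain homotopy through degree $k-1$ shows that any two lifts of a matrix are congruent modulo a bounded submodule.

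Fix a finite set $\Phi$ of lifts of a symmetric generating set of $\Gamma$. We include in $\Phi$ the identity, and multiplication by generators of $G$.

\begin{Lemma}\label{orbit}
There is a finitely generated submodule $R_0$ such that the submodules $R_{j+1}=\sum_{f\in\Phi}f(R_j)$ exhaust $R$.
\end{Lemma}

\begin{proof}
Choose $R_0$ so that the defining relations of $\Gamma$ hold modulo $R_0$. Then $V=R/\bigcup R_j$ is a $\Gamma$-module. It suffices to show that $V$ is finitely generated, for we can then enlarge $R_0$.

The projection $R\to V$ defines a $\Gamma$-invariant class $c\in H^{k+1}(G;V)$. Let $V_\alpha$ run over the quotients of $V$ by finitely generated $\Gamma$-submodules. Their direct limit is zero. Hence $\varinjlim H^i(G;V_\alpha)=0$ for $i\leq k$, and $\varinjlim H^*(\Gamma;V_\alpha)=0$. The Hochschild--Serre spectral sequence gives $\varinjlim H^{k+1}(G;V_\alpha)^\Gamma=0$.

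So $c$ vanishes for some $\alpha$, which means that $R\to V_\alpha$ extends to $E_k$. Then $V_\alpha$ is finitely generated, and hence so is $V$.
\end{proof}

Let $U\leq\SL_n(\Z)$ be finitely generated, and choose lifts of a finite symmetric generating set. Call $U$ \emph{tame} if every bounded set lies in a bounded submodule invariant under these lifts. Any lift of an element of $U$ preserves all sufficiently large invariant submodules. So tameness is independent of the choices, and it passes to finitely generated subgroups.

\begin{Lemma}\label{tame}
For each ordering of the standard basis, the group of upper unitriangular matrices is tame.
\end{Lemma}

\begin{proof}
First let $P$ be as in \S\ref{sec:column}. Let $E'$ be a free resolution for $\Gamma_P$, and let $\iota\colon E\to E'$ be a $G$-linear chain map over $\Z$. If $f$ lifts $\gamma\in\Gamma_P$, then $\gamma^{-1}\iota f$ and $\iota$ are homotopic. On $R$ they therefore agree modulo a finitely generated module of boundaries.

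Let $u$ run over all words in the lifts chosen for $P$, and let $x$ run over a finite subset of $R$. By induction on the length of $u$, all $\iota u(x)$ lie in one finitely generated $\Z\Gamma_P$-module of boundaries.

Now $H_k(G;\prod\Z G)$ is the quotient of $\prod R$ by the bounded families. We have shown that the family $(u(x))$ dies in $H_k(\Gamma_P;\prod\Z\Gamma_P)$. By Theorem \ref{column} it is bounded. So $P$ is tame, and hence each elementary matrix generates a tame group.

It remains to show that $U\langle t\rangle$ is tame whenever $U$ and $\langle t\rangle$ are tame and $t$ normalizes $U$. Let $f_\pm$ lift $t^{\pm1}$. Choose a large bounded submodule $N$ invariant under the lifts for $U$.

For each word $u$ in those lifts, we have $uf_\pm\equiv f_\pm u'$ modulo $N$ for another such word $u'$. This holds for single letters by the choice of $N$, and then in general by invariance. Let $N'$ be the smallest $f_\pm$-invariant submodule containing $N$. It is bounded. The congruences show that it is also invariant under the lifts for $U$.
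\end{proof}

\subsection{Uniform families}
Fix an index set $I$. A family $(f_i)_{i\in I}$ of lifts of matrices $(q_i)$ is \emph{uniform} if $\bigcup_if_i(B)$ is bounded whenever $B$ is. Identify two uniform families over the same matrices if they are termwise congruent modulo one bounded submodule. Composition makes the set of classes a monoid $\calL$.

Let $U$ be tame and finitely presented. Write each $q_i\in U$ as a word in the generators, and compose the corresponding lifts. This gives a uniform family. Its class does not depend on the words, because all defining relations hold modulo one bounded invariant submodule. For the same reason it does not depend on the generators or their lifts. We obtain homomorphisms $U^I\to\calL$, compatible with inclusions of such groups $U$.

Every defining relation of the Steinberg group $\St_n(\Z^I)$ takes place in a unitriangular group. So Lemma \ref{tame} gives a homomorphism
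$$\St_n(\Z^I)\to\calL.$$

We now use two theorems. Carter and Keller \cite{CK} proved that $\SL_n(\Z)$ is a product of finitely many cyclic groups generated by elementary matrices. Van der Kallen \cite{vdK} proved that, for $n\geq4$ and every commutative ring $A$, the kernel of $\St_n(A)\to\SL_n(A)$ is central.

By the first theorem and tameness, there is a uniform family of lifts $\theta_q$, indexed by all $q\in\SL_n(\Z)$. Take $I$ to be the set of pairs $(p,q)$. The families $(\theta_p)$, $(\theta_q)$ and $(\theta_{pq})$ all come from $\St_n(\Z^I)$, and so do the constant families. The second theorem gives a uniform family $(\zeta_{p,q})$ and an integer $C\geq1$ such that
\begin{equation}\label{central}
\theta_p\theta_q\equiv\zeta_{p,q}\theta_{pq}\quad\text{and}\quad\zeta_{p,q}f\equiv f\zeta_{p,q}\quad\text{modulo }R_C
\end{equation}
for all $p,q$ and all $f\in\Phi$.

Increase $C$ so that $\zeta_{p,q}(R_0)\subseteq R_C$ for all $p,q$. By induction, the second congruence gives
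\begin{equation}\label{linear}
\zeta_{p,q}(R_j)\subseteq R_{j+C}\qquad\text{for all }j.
\end{equation}

Choose $l$ such that each of the finitely many composites of $2C$ members of $\Phi$ is congruent modulo $R_l$ to the corresponding $\theta_q$. Then
\begin{equation}\label{fast}
R_{j+2C}\subseteq R_l+\sum_q\theta_q(R_j)\qquad\text{for all }j.
\end{equation}
Choose $l'\geq l$ with $\theta_q(R_l)\subseteq R_{l'}$ for all $q$. Combining the two leftmost factors by \eqref{central}, and using \eqref{linear}, we find by induction that
$$\theta_{q_1}\cdots\theta_{q_j}(R_l)\subseteq R_{l'+C(j-1)}.$$
Iterating \eqref{fast} now yields $R_{2Cj}\subseteq R_{l'+Cj}$ for all $j$.

For large $j$ this forces $R_i=R_{i+1}$ for some $i$. Then $R_i$ is $\Phi$-invariant, so $R=R_i$ by Lemma \ref{orbit}. Thus $G$ is of type $\FP_{k+1}$, which completes the induction.

\section{Subgroups containing a term of the lower central series}\label{sec:johnson}

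Let $H$ be a group of type $\FP_k$. The invariant $\Sigma^k(H;\Z)$ consists, up to a sign convention, of the rays of characters with $\nu(H,\chi)\geq k+1$ \cite{Bi}. It is open in the character sphere. A subgroup containing $[H,H]$ is of type $\FP_k$ if all nonzero characters vanishing on it lie in $\Sigma^k(H;\Z)$ \cite{BR}.

\subsection{The commutator subgroup}

\begin{Theorem}\label{sigma}
Let $n\geq3$, and let $G$ be $\IA_n$ or $\IO_n$. Then $\nu(G,\chi)\geq n-1$ for every nonzero character $\chi$.
\end{Theorem}

Put $L=\Z^n$. The Johnson homomorphism $J$ identifies the abelianization of $\IA_n$ with $\Hom(L,\wedge^2L)$; see \cite[\S3.1]{EH}. So the space of characters is the sum of two irreducible representations of $\SL_n(\R)$. Their highest weight vectors, for the various Borel subgroups, are the following.
\begin{itemize}
\item[(1)] $\chi(g)=(\alpha\wedge\beta)(J(g)\xi)$, where $\xi\in\R^n$, $\alpha,\beta\in(\R^n)^*$ and $\alpha(\xi)=\beta(\xi)=0$.
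\item[(2)] $\chi(g)=\alpha(\operatorname{tr}J(g))$, where $\operatorname{tr}\colon\Hom(L,\wedge^2L)\to L$ is contraction.
\end{itemize}
The first representation is the space of characters of $\IO_n$.

By \S\ref{sec:tame}, the rays for which the theorem fails form a closed invariant set. Suppose that it is nonempty. Apply to one of its points a matrix in general position, followed by powers of an integral matrix with distinct positive eigenvalues. The limit is a highest weight vector. Since $\SL_n(\Z)$ acts minimally on the flag variety \cite[Lemma 8.5]{Mo}, the set contains, up to sign, all characters of type (1) or all characters of type (2).

It therefore suffices to treat generic characters of each type. In type (1) we assume that $\omega(\xi)\neq0$ for all nonzero $\omega\in L^*$, and that $(\alpha\wedge\beta)(a\wedge b)\neq0$ for all independent $a,b\in L$. In type (2) we assume that $\alpha$ is injective on $L$.

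\begin{proof}[Proof for type (1)]
The character factors through $\IO_n$, and the kernel $F_n$ is of type $\FP_\infty$. So it suffices to treat $\IO_n$.

Consider a system of nonseparating spheres in $M_n$ with one piece $M_{m,s}$, where $m\geq2$, and with all other pieces simply connected. Let $H\leq G_{m,s}$ be the preimage of $\IO_n$. We show by induction on $m$ that
\begin{equation}\label{bound}
\nu(H,\chi)\geq m+s-2.
\end{equation}

The group $H$ has the normal subgroup $N=[F_m,F_m]^s$. Pushing a boundary sphere along $[a,b]$ has Johnson image $\pm\omega\otimes(a\wedge b)$, where $\omega\neq0$ is the class of that sphere. So $\chi$ is nonzero on every factor of $N$, and $\nu(N,\chi)\geq s$ by (N1).

Let $H$ act on the complex of systems in $M_m$ with connected complement. This complex has $\dep\geq m$ \cite{Ha}. By (N2), it suffices to estimate the contribution of a simplex $\tau$ with $j$ spheres.

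If $j\geq m-1$, its stabilizer contains $N$. So it contributes in degrees at least $j-1+s\geq m+s-2$.

If $j\leq m-2$, let the stabilizer act on $T_\tau^{\,s}$. The stabilizer of a $d$-cube is a group of the same kind, with parameters $m-j$ and $s-d+2j$. By induction, it contributes in degrees at least
$$(j-1)+d+(m-j)+(s-d+2j)-2\geq m+s-1.$$
This proves \eqref{bound}.

For $\IO_n$ itself we have $m=n$ and $s=0$, and the same argument gives one more degree. Simplices with $j\leq n-2$ contribute in degrees at least $n-1$, as just computed. Those with $j=n$ have dimension $n-1$. If $j=n-1$, the stabilizer contains the automorphism conjugating one basis element by another. The character is nonzero on it, so this simplex also contributes in degrees at least $n-1$.
\end{proof}

\begin{proof}[Proof for type (2)]
Consider a piece $M_{m,s}$, with $m\geq1$, of a system of separating spheres in $M_{n,1}$. Let $p$ be its boundary sphere facing $\partial M_{n,1}$. Assume that each other boundary sphere bounds a region of positive rank. If that rank is $b$, pushing the sphere along $a$ has character $\pm b\,\alpha(a)$. We show by induction on $m$ that $\nu(G_{m,s},\chi)\geq m+s-2$. The case $(m,s)=(n,1)$ is the desired statement.

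Let $\calO$ be the complex of chains of nested separating spheres around $p$ in $M_{m,1}$, with all pieces of positive rank. The group $\IA_m$ acts on $\calD_m$ through a splitting of $G_{m,2}\to\IA_m$, and forgetting the second point is an equivariant map $\calD_m\to\calO$.

The kernel $F_m^{s-1}$ of $G_{m,s}\to\IA_m$ has $\nu\geq s-1$. By (N2) for $\calD_m$, the equivariant Novikov homology of $\calO$ maps onto that of $G_{m,s}$ in degrees less than $m+s-2$.

For a simplex $\tau$ of $\calO$, the stabilizer of a $d$-cube of $T_\tau^{\,s-1}$ is a product of groups $G_{m_i,s_i}$ of the same kind. They satisfy $m_i<m$ and
$$d+\sum_i(m_i+s_i-2)=m+s-2.$$
The claim follows from (N1).
\end{proof}

\subsection{The deeper terms}

\begin{Proposition}\label{deep}
Let $k\geq1$. If $G$ and $[G,G]$ are of type $\FP_k$, then so is $\gamma_jG$ for every $j$.
\end{Proposition}

\begin{proof}
Suppose that $H=\gamma_jG$ is of type $\FP_k$, where $j\geq2$. Let $\chi$ be a nonzero character of $H$ vanishing on $\gamma_{j+1}G$. We must show that $\nu(H,\chi)\geq k+1$.

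Put $\Lambda=\Nov(H,\chi)$, and let $\Lambda_t$ consist of the elements supported in $\{\chi\geq t\}$. Suppose that the first nonzero group $A=H_i(H;\Lambda)$ has $i\leq k$. Then $A$ is a finitely generated left $\Lambda$-module. Let $A_0$ be the $\Lambda_0$-span of a finite generating set.

Since $\chi$ is $G$-invariant, conjugation gives a semilinear action of $G$ on $A$, in which $H$ acts by left multiplication. Hence there is a constant $C$ such that $gA_0\subseteq\Lambda_{-C|g|}A_0$ for all $g\in G$, where $|g|$ is word length in $G$.

Choose a commutator $[g_1,\dots,g_j]$ on which $\chi$ is negative, and put $z=[g_1^t,\dots,g_j^t]$. Then $|z|=O(t)$, while $\chi(z)$ is a fixed negative multiple of $t^j$. For large $t$ we obtain $A_0\subseteq\Lambda_1A_0$. As $\Lambda_1$ lies in the Jacobson radical of $\Lambda_0$, Nakayama's lemma gives $A_0=0$. This is a contradiction.
\end{proof}

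\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ is of type $\FP_{n-2}$ by \S\ref{sec:tame}. So is $[G,G]$ by Theorem \ref{sigma}, and so is $\gamma_NG$ by Proposition \ref{deep}. The quotient $K/\gamma_NG$ is finitely generated and nilpotent, and hence of type $\FP_\infty$. Therefore $K$ is of type $\FP_{n-2}$.
\end{proof}

\end{document}
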